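\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ordRes}{\operatorname{ordRes}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Dir}{\operatorname{Dir}}
\def\Berk{{\rm Berk}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\Kbar{{\overline{K}}}
\def\hhat{{\widehat{h}}}
\def\tphi{{\widetilde{\varphi}}}
\def\Bd{{\mathbf B}}

\begin{document}
\title{Bad Reduction and the Dynamical Lehmer Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a rational function of degree $d \ge 2$ over a number field.
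We show that one place of bad reduction, of a suitable kind, forces every wandering point
of degree at most $D$ to have canonical height at least $\exp(-A(\log D)^A)$, and every
preperiodic point of degree at most $D$ to have at most $A(\log D)^A$ points in its orbit.
For each $d \ge 3$, these bounds hold for all $D$ for a positive proportion of the maps
over $\QQ$, and for infinitely many $D$ for a set of maps of density one.
The places used for this are primes which divide the minimal resultant exactly once.
\end{abstract}

\maketitle

Let $K$ be a number field, and let $\varphi(z) \in K(z)$ have degree $d \ge 2$.
Write $\varphi^n$ for the $n$-th iterate of $\varphi$ and $\hhat$ for its canonical height.
The {\em degree} of a point $P \in \PP^1(\Kbar)$ is $[K(P):K]$.
One has $\hhat(P) = 0$ exactly when $P$ is preperiodic; the other points are called {\em wandering}.

The dynamical Lehmer conjecture (\cite{Sil}, Conjecture 3.25) asserts that $\hhat(P) \ge c/D$
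for wandering points of degree $D$. For a general $\varphi$, the best published bounds we know
come from a theorem of Baker (\cite{Ba}, Theorem 1.14). It implies that
$\hhat(P) \ge \exp(-CD\log D)$, and that a preperiodic orbit of degree $D$ has $O(D \log D)$ points.
Bounds polynomial in $1/D$ are known for maps coming from algebraic groups (see e.g.\ \cite{Do}),
for classes of postcritically finite polynomials (Habegger and Schmidt \cite{HS1}, \cite{HS2}),
and for polynomials of Frobenius type (Mello \cite{Me}).

In this paper we obtain bounds from bad reduction. Rumely (\cite{Ru}) studied the failure of
good reduction through the minimal resultant, viewed on the Berkovich line, and asked what
arithmetic information the minimal resultant carries. We will see that a single prime dividing it
can control the heights and orbits of all algebraic points.

\smallskip
Fix a nonarchimedean place $v$ of $K$, of residue characteristic $p$. Let $\PP^1_\Berk$ be the
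Berkovich projective line over $\CC_v$, let $\zeta_G$ be its Gauss point, and put
$\HH_\Berk = \PP^1_\Berk \backslash \PP^1(\CC_v)$. Let $\mu$ be the canonical measure of $\varphi$.
Its support $J$ is the Julia set. The spherical derivative and the Lyapunov exponent are
\begin{equation*}
\varphi^{\#}(z) \ = \ |\varphi'(z)| \, \frac{\max(1,|z|)^2}{\max(1,|\varphi(z)|)^2} \ , \qquad
L \ = \ \int \log \varphi^{\#} \, d\mu \ .
\end{equation*}
For these notions see (\cite{BR}, Chapter 10) and (\cite{FRL2}).

We call $v$ an {\em expanding place} for $\varphi$ if $L > 0$ and $J$ contains no critical point of $\varphi$.
We say $\varphi$ has a {\em ramified annulus} at $v$ if, after passing to an iterate and changing
coordinates over $\Kbar$, there are a $\rho_0 < 1$ and an integer $e \ge 2$ prime to $p$ such that
$|\varphi(z)| = |z|^e$ for $\rho_0 < |z| < 1$, and $J$ meets $\{\rho < |z| < 1\}$ for every $\rho < 1$.

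Given $A \ge 1$ and an integer $D \ge 3$, let $\Bd(A,D)$ be the following statement.
\begin{quote}
{\em Each $P \in \PP^1(\Kbar)$ of degree at most $D$ either is preperiodic, with at most
$A(\log D)^A$ points in its orbit, or satisfies $\hhat(P) \ge \exp(-A(\log D)^A)$.}
\end{quote}

\begin{theorem}[Main Theorem] \label{MainThm}
Let $v$ be an expanding place for $\varphi$.

$(A)$ If $J$ contains a point of $\HH_\Berk$, there is an $A$ such that $\Bd(A,D)$ holds
for infinitely many $D$.

$(B)$ If $\varphi$ has a ramified annulus at $v$, there is an $A$ such that $\Bd(A,D)$ holds
for all $D \ge 3$.
\end{theorem}

This does not prove the dynamical Lehmer conjecture for any map: the height bound is quasi-polynomial
in $1/D$, not linear. It replaces $D \log D$ in Baker's bounds by a power of $\log D$.
We note some consequences and limitations.

\smallskip
(1) When $\Bd(A,D)$ holds for all $D$, there is a $c > 0$ such that for large $n$,
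every point of exact period $n$ has degree at least $\exp(c\,n^{1/A})$.

\smallskip
(2) In the same situation, let $\alpha \in \PP^1(\Kbar)$ be a point which is not periodic. For large $n$, every
solution of $\varphi^n(P) = \alpha$ has degree at least $\exp(c\,n^{1/A})$. Indeed, either
$\hhat(P) = d^{-n}\hhat(\alpha) > 0$, or $P$ is preperiodic with more than $n$ points in its orbit.

\smallskip
(3) Part (B) applies to every cubic polynomial which has a finite periodic critical point and fails
to have potential good reduction at some place with $p \ge 5$ (Example 2.2).

\smallskip
(4) The condition $L > 0$ cannot be dropped. There are Latt\`es maps which satisfy all the other
hypotheses, and for which $\Bd(A,D)$ fails for every large $D$ (Example 2.3).

\medskip
Our second theorem reads off the hypotheses from the resultant. Normalize $\ord$ so that a
uniformizer $\pi$ of $K_v$ has $\ord(\pi) = 1$, and let $k$ be the residue field of $K_v$.
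Suppose $v$ divides the minimal resultant of $\varphi$ over $K$ (\cite{Sil}, \S4.11) exactly once,
and choose coordinates over $K$ in which $\ordRes(\varphi) = 1$.
If $(F,G)$ is a normalized representation of $\varphi$, its Sylvester matrix has corank $1$ modulo $\pi$.
Hence the reductions of $F$ and $G$ have a greatest common divisor of degree $1$.
Its zero $a \in \PP^1(k)$ is called the {\em hole}. Cancelling it leaves a map $\tphi$ of degree $d-1$.

\begin{theorem} \label{ResThm}
Suppose $d \ge 3$ and $\ordRes(\varphi) = 1$ at $v$. Assume the hole $a$ is not periodic under $\tphi$,
and is not of the form $\tphi^{\,n}(c)$ with $n \ge 0$ and $c$ a critical point of $\tphi$.

$(A)$ There is an $A$ such that $\Bd(A,D)$ holds for infinitely many $D$.

$(B)$ Suppose there are a prime $\ell$ and a constant $\kappa$ such that for each $j \ge 1$, some point of
$\bigcup_{n \le \kappa j} \tphi^{\,-n}(a)$ has degree over $k$ divisible by $\ell^j$.
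Then there is an $A$ such that $\Bd(A,D)$ holds for all $D \ge 3$.

$(C)$ Order the maps of degree $d$ over $\QQ$ by the height of their coefficients.
Those to which $(A)$ applies at some prime have density $1$.
Those to which $(B)$ applies at some prime have positive lower density.
\end{theorem}

The idea of the proof is to use Baker's inequality twice. Applied to a long orbit of small points,
it shows that the orbit visits every $v$-adic ball which is not too rare.
We choose an element $\sigma$ of the local Galois group which fixes all the common balls and moves a rare one.
Then $\sigma$ moves the points of the orbit, although it fixes their itineraries for long stretches.
By expansion, some point of the orbit has many conjugates $x$ for which $\sigma(x)$ is extremely close to $x$
but different from it. This violates Baker's inequality for the set of conjugates of that point.

Comparing a point with its image under a local Galois element is an idea familiar from
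Amoroso and Dvornicich (\cite{AD}). Pottmeyer (\cite{Po}) and Looper (\cite{Lo}) used the Julia set at a bad place
to prove Bogomolov properties for certain infinite extensions. The regularization in Lemma \ref{EnergyLemma}
is that of Favre and Rivera-Letelier (\cite{FRL1}). Lemma \ref{LDLemma} is a standard large deviation argument,
and the record times in Proposition \ref{TightProp} are a simple form of Pliss's hyperbolic times.

In Section \ref{ProofSection} we prove Theorems \ref{MainThm} and \ref{ResThm}.
Section \ref{ExamplesSection} contains examples, and Section \ref{QuestionsSection} describes what remains open.

\section{Proof of the Main Theorems} \label{ProofSection}

Put $\Gamma = \Gal(\Kbar/K)$, with Haar probability measure $d\gamma$. For each place $w$ of $K$, fix an embedding
$\Kbar \subset \CC_w$ and put $n_w = [K_w:\QQ_w]/[K:\QQ]$.
Write $\|x,y\|$ for the chordal distance on $\PP^1(\CC_v)$, and also for its extension to $\PP^1_\Berk$,
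the spherical kernel. Put $\diam(\xi) = \|\xi,\xi\|$. For $x \in \PP^1(\CC_v)$ and $0 < s < 1$,
the {\em ball} $B(x,s)$ is the open set $\{\xi \in \PP^1_\Berk : \|\xi,x\| < s\}$.

The group $G_v = \Gal(\Kbar_v/K_v)$ acts on $\PP^1_\Berk$. It commutes with $\varphi$, and preserves
$\|\cdot,\cdot\|$ and $\mu$. The letter $C$ denotes positive constants which may change from line to line.
They depend only on $\varphi$, $K$, $v$ and the radius $r$ chosen below.

We use the following facts about the normalized Arakelov--Green's functions $g_w$ of $\varphi$.

\smallskip
(G1) For distinct $x, y \in \PP^1(\Kbar)$, one has
$\sum_w n_w \int_\Gamma g_w(\gamma x, \gamma y) \, d\gamma = \hhat(x) + \hhat(y)$.
Also $g_w \ge 0$ for all but finitely many $w$. See (\cite{Ba}, \S1).

\smallskip
(G2) For each $w$ there is a $C_w$ such that $\sum_{i \ne j} g_w(x_i,x_j) \ge -C_w N \log N$
for any $N \ge 2$ distinct points of $\PP^1(\CC_w)$. This is (\cite{Ba}, Theorem 1.1).

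\smallskip
(G3) One has $g_v(x,y) = -\log\|x,y\| + u(x) + u(y)$, where $u$ is continuous on $\PP^1_\Berk$ and is
H\"older continuous on $\PP^1(\CC_v)$, say with exponent $\beta$. See (\cite{FRL1}, \S6).

\smallskip
(G4) Call $f$ a {\em test function} if it is continuous, piecewise affine on a finite subtree of $\HH_\Berk$,
and constant on each branch off that tree. Put $\Dir(f) = \int (f')^2$, the integral being taken
with respect to path length. For each finitely supported probability measure $\nu$ on $\HH_\Berk$,
the energy $I(\nu) = \iint g_v \, d\nu \, d\nu$ is non-negative, and
$|\int f \, d\nu - \int f \, d\mu|^2 \le \Dir(f) \, I(\nu)$. See (\cite{FRL1}, \S4).

\smallskip
Until the proof of Theorem \ref{ResThm}, we assume $v$ is an expanding place.
The function $\varphi^{\#}$ is continuous on $\PP^1_\Berk$ and vanishes only at critical points,
so there is an $m > 0$ with $\varphi^{\#} \ge m$ on $J$. Put
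\begin{equation*}
\lambda \ = \ \log \max(\varphi^{\#}, m) \ , \qquad M \ = \ \max \lambda \ .
\end{equation*}
Then $\lambda$ is a test function, and $M \ge \int \lambda \, d\mu = L > 0$.
For any function $f$, write $S_n f = \sum_{i=0}^{n-1} f \circ \varphi^i$.

\begin{lemma} \label{ScalingLemma}
For all sufficiently small $r > 0$ the following holds. If $x \in J \cap \PP^1(\CC_v)$, then $\varphi^{\#}$
is constant on $B(x,2r)$, and $\varphi$ multiplies distances between type {\rm I} points of $B(x,2r)$
by $\varphi^{\#}(x)$. For $s \le 2r$, it maps $B(x,s)$ onto $B(\varphi(x), \varphi^{\#}(x) s)$.
\end{lemma}

\begin{proof}
Let $R = |\Res(F,G)|$ for a normalized representation $(F,G)$. Composing on each side with
invertible integral matrices changes neither $R$ nor chordal distances, so we can assume $x = \varphi(x) = 0$.
Then $|G(0,1)| \ge R$. For $|z| < R$ we have $|G(z,1)| = |G(0,1)|$ and $|F(z,1)| \le |z|$, so $|\varphi(z)| < 1$.
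Thus $\varphi(z) = \sum_{i \ge 1} a_i z^i$ with $|a_i| \le R^{-i}$ and $|a_1| = \varphi^{\#}(x) \ge m$.
Take $2r < mR^2$; note that $mR^2 \le R$. Then $|a_i| (2r)^{i-1} < |a_1|$ for all $i \ge 2$,
and the assertions follow.
\end{proof}

Fix such an $r$, with $8r < 1$. We are free to shrink it later.
Fix $0 < s_0 < r$ so small that $\lambda$ is constant on every closed ball of radius $s_0$.
For $N \ge 2$, put $s_N = s_0 N^{-1/\beta}$.

\begin{lemma} \label{EnergyLemma}
To each set $X \subset \PP^1(\CC_v)$ of $N \ge 2$ points one can attach a number $\cE(X) \ge 0$
with the following properties.

$(A)$ $\big|\frac{1}{N}\sum_{x \in X} \lambda(x) - L \big| \le C \sqrt{\cE(X)}$.

$(B)$ For any $y_1, \ldots, y_q \in \PP^1(\CC_v)$, the proportion of points of $X$ in $\bigcup_i B(y_i,2r)$
is at least $\mu\big(\bigcup_i B(y_i,r)\big) - \sqrt{2q\,\cE(X)}$.

$(C)$ $\sum_{x \ne y \in X} \log^+(s_N/\|x,y\|) \le N^2 \cE(X)$.

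$(D)$ If $X \subset \PP^1(\Kbar)$ and $\hhat \le 1/N$ on $X$, then
$\int_\Gamma \cE(\gamma X) \, d\gamma \le C (\log N)/N$.
\end{lemma}

\begin{proof}
For $x \in X$, let $\xi_x$ be the boundary point of $B(x,s_N)$, and put $\nu = \frac{1}{N} \sum_x \delta_{\xi_x}$.
Then $\|\xi_x,\xi_y\| = \max(\|x,y\|,s_N)$. By (G3), $|u(x) - u(\xi_x)| \le C/N$. Hence
$g_v(\xi_x,\xi_x) \le C \log N$, and for $x \ne y$
\begin{equation*}
g_v(x,y) \ \ge \ g_v(\xi_x,\xi_y) + \log^+(s_N/\|x,y\|) - C/N \ .
\end{equation*}
Summing, we find a constant $C_1$ such that
\begin{equation*}
\cE(X) \ := \ \frac{1}{N^2} \sum_{x \ne y} g_v(x,y) + C_1 \frac{\log N}{N}
\ \ge \ I(\nu) + \frac{1}{N^2} \sum_{x \ne y} \log^+ \frac{s_N}{\|x,y\|} \ .
\end{equation*}
This gives (C), and (A) follows from (G4). For (B), apply (G4) to
\begin{equation*}
f(\xi) \ = \ \max_i \, \min\Big(1, \ \frac{\log^+(2r/\|\xi,y_i\|)}{\log 2}\Big) \ .
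\end{equation*}
This function is $1$ on the balls $B(y_i,r)$ and vanishes outside the balls $B(y_i,2r)$.
It satisfies $f(\xi_x) = f(x)$ and $\Dir(f) \le q/\log 2 \le 2q$.
For (D), sum (G1) over all pairs of distinct points of $X$. Then bound the terms with $w \ne v$ from below,
using (G2) at the finitely many $w$ where $g_w$ takes negative values.
\end{proof}

We next show that nearly all of $\mu$ lies in a limited number of balls of radius $r$.

\begin{lemma} \label{LDLemma}
If $f$ is continuous on $J$ and $\int f \, d\mu > 0$, then $\mu(\{S_n f \le 0\})$ tends to $0$ exponentially in $n$.
\end{lemma}

\begin{proof}
Put $(\Lambda f)(y) = \frac{1}{d} \sum_{\varphi(x) = y} f(x)$, counting preimages with multiplicity.
The operator $\Lambda$ preserves continuous functions on $J$. Since $\varphi^*\mu = d\cdot\mu$, we have
$\int f \cdot (h \circ \varphi) \, d\mu = \int (\Lambda f) \, h \, d\mu$.
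No point of $J$ is exceptional, so the equidistribution theorem for preimages (\cite{FRL2}, Th\'eor\`eme A)
gives $(\Lambda^j h)(y) \to \int h \, d\mu$ for every continuous $h$ and every $y \in J$.
By dominated convergence, $\mu$ is the only $\Lambda$-invariant probability measure on $J$.

It follows that $\frac{1}{q}\sum_{j=1}^q \Lambda^j f \to \int f \, d\mu$ uniformly on $J$.
Indeed, for any points $y_q \in J$, each weak limit of the measures
$h \mapsto \frac{1}{q}\sum_{j=1}^q (\Lambda^j h)(y_q)$ is $\Lambda$-invariant.
Choose $q$ with $\Lambda^q(S_q f) = \sum_{j=1}^q \Lambda^j f \ge 1$ on $J$.
For small $t > 0$ we then have $\Lambda^q(e^{-tS_q f}) \le 1 - t/2$ on $J$. Therefore
\begin{equation*}
\int e^{-t S_{n+q} f} \, d\mu \ = \ \int \Lambda^q(e^{-tS_q f}) \, e^{-tS_n f} \, d\mu
\ \le \ (1 - t/2) \int e^{-tS_n f} \, d\mu \ .
\end{equation*}
Now use $\mu(\{S_n f \le 0\}) \le \int e^{-tS_n f} d\mu$.
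\end{proof}

\begin{proposition} \label{TightProp}
The measure $\mu$ is carried by $\PP^1(\CC_v)$. There is a $c \in (0,1]$ such that for each $\varepsilon \in (0,1)$,
the balls of radius $r$ and mass at least $\varepsilon$ have total mass at least $1 - C\varepsilon^c$.
\end{proposition}

\begin{proof}
First note that $\diam(\varphi(\xi)) \ge \varphi^{\#}(\xi) \diam(\xi)$ on $\HH_\Berk$.
By continuity along paths, it is enough to check this at type II points. After integral changes of coordinates
in the source and target, $\xi$ and $\varphi(\xi)$ correspond to discs about $0$ of radii $s, s' \le 1$.
Then $\varphi^{\#}(\xi) = |\varphi'|_\xi \le |\varphi|_\xi/s = s'/s$.
Iterating gives $\diam(\xi) \le e^{-S_n\lambda(\xi)}$ for $\xi \in J$.
By Lemma \ref{LDLemma} for $\lambda - L/2$ and the Borel--Cantelli lemma, $S_n \lambda \to \infty$ almost everywhere.
This proves the first assertion.

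The balls of radius $r$ are open and cover a set of full measure. By regularity of $\mu$, there are a finite set
$Y \subset \PP^1(\CC_v)$ and a continuous function $\chi$ with values in $[0,1]$, vanishing outside
$\Omega = \bigcup_{y \in Y} B(y,r)$, such that $\int \chi \, d\mu > 1 - L/(4M)$.
Apply Lemma \ref{LDLemma} to $\lambda - L/2$ and to $\chi \circ \varphi - 1 + L/(4M)$.
We obtain a $b > 0$ such that, outside a set of mass $Ce^{-bn}$, each $x \in J \cap \PP^1(\CC_v)$ satisfies
\begin{equation} \label{Typical}
S_n\lambda(x) \, > \, \frac{nL}{2} \ , \qquad
\#\{1 \le j \le n : \varphi^j(x) \notin \Omega\} \, < \, \frac{nL}{4M} \ .
\end{equation}

Fix such an $x$, and write $S_j$ for $S_j\lambda(x)$. Call $j \in [1,n]$ a {\em record} if $S_j \ge S_i$
for $0 \le i < j$. The running maximum of the $S_j$ increases only at records, and then by at most $M$.
So there are more than $nL/(2M)$ records. By (\ref{Typical}), some record $j$ has $\varphi^j(x) \in \Omega$.
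The balls $B(\varphi^i(x), re^{S_i - S_j})$ for $0 \le i \le j$ have radius at most $r$.
By Lemma \ref{ScalingLemma}, $\varphi$ maps each of them onto the next, and the last one contains a point of $Y$.
Hence $B(x,r)$ contains a point of $\varphi^{-j}(Y)$.

Thus all but $Ce^{-bn}$ of the mass lies in at most $\#Y \cdot d^{n+1}$ balls of radius $r$.
Those among them of mass less than $\varepsilon$ carry at most $\#Y \cdot d^{n+1}\varepsilon$.
To finish, take $n$ with $d^n \le \varepsilon^{-1/2} < d^{n+1}$.
\end{proof}

By a {\em cell} we mean a ball of radius $2r$. Its {\em weight} is the largest mass of a ball of radius $r$ inside it.
Let $\cF(\varepsilon)$ be the set of cells of weight at least $\varepsilon$. It has at most $1/\varepsilon$ elements,
and $G_v$ permutes them. A cell of positive weight contains a type I point of $J$,
so Lemma \ref{ScalingLemma} applies to it.

The next proposition is the heart of the argument. The exponent $c$ is the one in Proposition \ref{TightProp}.

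\begin{proposition} \label{KeyProp}
There is a constant $C_0$ with the following property. Let $0 < \delta \le \varepsilon < 1$, and suppose some
$\sigma \in G_v$ fixes every cell in $\cF(\varepsilon)$ and moves some cell in $\cF(\delta)$. Let $D \ge 3$ satisfy
\begin{equation} \label{DRange}
C_0 \log D \ \le \ \varepsilon^{-c/2} \ .
\end{equation}
Put $T = 4\delta^{-4}$. Then each $P$ of degree at most $D$ either has fewer than $T$ points in its orbit,
or satisfies $\hhat(P) > d^{-T}/(TD)$.
\end{proposition}

\begin{proof}
By taking $C_0$ large we can assume $\varepsilon$ is as small as we wish. Below, $o(1)$ denotes a quantity
which tends to $0$ with $\varepsilon$, uniformly in $\delta$, $\sigma$, $D$ and $P$. Put
\begin{equation*}
n \ = \ \lfloor \varepsilon^{-c/2} \rfloor \ , \qquad N \ = \ n \lceil \delta^{-3} \rceil \ ,
\end{equation*}
so that $\delta^{-3} \le N \le T/2$. Suppose the conclusion fails for $P$. Then the points $P_i = \varphi^i(P)$,
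for $0 \le i < 2N$, are distinct and have canonical height at most $1/(ND)$.
Put $X = \{P_0, \ldots, P_{N-1}\}$ and $X' = \{P_N, \ldots, P_{2N-1}\}$. By Lemma \ref{EnergyLemma}(D),
\begin{equation} \label{MeanEnergy}
\int_\Gamma \big(\cE(\gamma X) + \cE(\gamma X')\big) \, d\gamma \ \le \ C \delta^3 \log(1/\delta) \ .
\end{equation}

Choose $\gamma \in \Gamma$ and $j \in \{0, n, 2n, \ldots, N-n\}$ uniformly and independently,
and put $x = \gamma P_j$. We estimate the probabilities of three events.

\smallskip
(i) {\em With probability $1 - o(1)$, we have $\sigma(x) \ne x$.}
Let $B$ be a cell in $\cF(\delta)$ moved by $\sigma$. By Lemma \ref{EnergyLemma}(B), the set $\gamma X'$ meets $B$
unless $2\cE(\gamma X') \ge \delta^2$. By (\ref{MeanEnergy}), the latter has probability at most $C\delta\log(1/\delta)$.
Distinct cells are disjoint, so $\sigma$ moves every point of $B$. Each point of $\gamma X'$ is an iterate of $x$.
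Hence if $\gamma X'$ meets $B$, then $\sigma$ moves $x$.

\smallskip
(ii) {\em With probability $1 - o(1)$, each of $x, \varphi(x), \ldots, \varphi^{n-1}(x)$ lies in a cell
of $\cF(\varepsilon)$.}
Apply Lemma \ref{EnergyLemma}(B) to $\gamma X$ and the balls of radius $r$ and mass at least $\varepsilon$.
There are at most $1/\varepsilon$ of them. By Proposition \ref{TightProp} and (\ref{MeanEnergy}),
the expected number of exceptions among these $n$ points is at most
\begin{equation*}
C n \Big( \varepsilon^c + \sqrt{\varepsilon^{-1} \delta^3 \log(1/\delta)} \, \Big) \ = \ o(1) \ .
\end{equation*}

\smallskip
(iii) {\em With probability at least $\theta := L/(4M)$, we have $S_n\lambda(x) \ge nL/2$.}
By Lemma \ref{EnergyLemma}(A) and (\ref{MeanEnergy}), the mean of $\frac{1}{n}S_n\lambda(x)$ is
$L + o(1) \ge 3L/4$. The claim follows because $\frac{1}{n}S_n\lambda \le M$.

\smallskip
Consequently there is a $j$ such that (i), (ii) and (iii) all hold for a proportion at least $\theta/2$
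of the conjugates $x$ of $P_j$. Fix such a conjugate. By (ii), for each $i < n$ the points $\varphi^i(x)$ and
$\varphi^i(\sigma(x)) = \sigma(\varphi^i(x))$ lie in the same cell of $\cF(\varepsilon)$.
By Lemma \ref{ScalingLemma} and (iii),
\begin{equation*}
1 \ \ge \ \|\varphi^n(x), \varphi^n(\sigma(x))\| \ = \ e^{S_n\lambda(x)} \|x,\sigma(x)\|
\ \ge \ e^{nL/2} \|x,\sigma(x)\| \ .
\end{equation*}

Let $Z$ be the set of conjugates of $P_j$ over $K$, and put $D' = \#Z$. By (i), $2 \le D' \le D$,
and $\sigma(x)$ is a point of $Z$ other than $x$. The set $Z$ is stable under $\Gamma$, and $\hhat \le 1/D'$ on it.
Parts (C) and (D) of Lemma \ref{EnergyLemma} give
\begin{equation*}
\frac{\theta}{2} D' \Big( \frac{nL}{2} + \log s_{D'} \Big) \ \le \ (D')^2 \cE(Z) \ \le \ C D' \log D' \ .
\end{equation*}
Hence $n \le C \log D$. For large $C_0$ this contradicts (\ref{DRange}).
\end{proof}

\begin{lemma} \label{GrowthLemma}
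Suppose there are a $\tau \in G_v$, a prime $\ell$ and a $b > 1$ such that for each $j \ge 1$,
some cell in $\cF(b^{-j})$ has a $\tau$-orbit of length divisible by $\ell^j$.
Then for some $A$, $\Bd(A,D)$ holds for all $D \ge 3$.
\end{lemma}

\begin{proof}
Given $D$, define $\varepsilon$ by equality in (\ref{DRange}). Let $q$ be the least common multiple of the positive
integers up to $1/\varepsilon$, and put $\sigma = \tau^q$. Since $\#\cF(\varepsilon) \le 1/\varepsilon$,
the element $\sigma$ fixes each cell in $\cF(\varepsilon)$. Let $j$ be least with $\ell^j > 1/\varepsilon$.
Then $\ell^j \nmid q$, so $\sigma$ moves a cell in $\cF(\delta)$, where $\delta = \min(\varepsilon, b^{-j})$.
Since $1/\delta \le C(\log D)^C$, Proposition \ref{KeyProp} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
(A) Take $\xi \in J \cap \HH_\Berk$, and choose $r$ with $8r < \diam(\xi)$.
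Let $H_i \subset G_v$ be the subgroup fixing each cell in $\cF(2^{-i})$.
It is open, since each cell contains an algebraic point. We claim that the decreasing sequence $(H_i)$
does not stabilize.

Suppose it does. Then there is a finite extension $E/K_v$ whose absolute Galois group fixes every cell of
positive weight. Ax's theorem (\cite{Ax}) says that for $x \in \overline{E}$ there is a $y \in E$ with
\begin{equation*}
|x - y| \ \le \ p^{\,p/(p-1)^2} \max_{\sigma \in \Gal(\overline{E}/E)} |\sigma(x) - x| \ ,
\end{equation*}
where $|p| = 1/p$. The constant here is at most $4$. Apply this to an algebraic point of each such cell, using
the coordinate $z$ or $1/z$. It shows that each cell of positive weight lies in a ball $B(y,8r)$ with $y \in \PP^1(E)$.
There are only finitely many such balls, since $\PP^1(E)$ is compact. By Proposition \ref{TightProp} they carry
all of $\mu$, so $J$ lies in the union of their closures. This contradicts $\diam(\xi) > 8r$.

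Thus $H_{i+1} \ne H_i$ for infinitely many $i$. For each large $i$ of this kind, apply Proposition \ref{KeyProp} with
$\varepsilon = 2^{-i}$, with $\delta = \varepsilon/2$, and with $D$ the largest integer satisfying (\ref{DRange}).
Then $T \le C(\log D)^{8/c}$, which proves (A).

\smallskip
(B) Passing to an iterate, extending $K$, and changing coordinates all preserve the hypotheses.
The conclusion for the new map implies the conclusion for $\varphi$, with a larger $A$.
So we can assume that $|\varphi(z)| = |z|^e$ for $\rho_0 < |z| < 1$.
On this annulus $\varphi(z) = a_e z^e(1 + h(z))$ with $|a_e| = 1$ and $|h| < 1$.
Hence $\varphi$ maps each circle $|z| = \rho$ in it onto the circle $|z| = \rho^e$.
Since $p \nmid e$, we also have $\varphi^{\#}(z) = |z|^{e-1}$ there.

The annulus meets $J$, so it has positive mass and contains a type I point $y_0 \in J$.
Choose $r$ with $2r < |y_0|$. Choose points $y_j \in J$ with $\varphi(y_j) = y_{j-1}$ and $|y_j| = |y_0|^{1/e^j}$.
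Each $\varphi^{\#}(y_i)$ is at most $1$, and $\prod_{i=1}^j \varphi^{\#}(y_i) \ge |y_0|$.
By Lemma \ref{ScalingLemma}, the image $\varphi^j(B(y_j,r))$ contains $B(y_0, r|y_0|)$. Therefore
\begin{equation} \label{WeightBound}
\mu(B(y_j,r)) \ \ge \ d^{-j} \mu\big(B(y_0,r|y_0|)\big) \ > \ 0 \ .
\end{equation}

Let $\ell$ be a prime dividing $e$. If $\tau$ lies in the inertia group, the reduction of $\tau(y)/y$ depends only on
$\ord(y)$ modulo $\ZZ$. This defines a homomorphism $\omega_\tau : \QQ/\ZZ \to \overline{k}^{\times}$,
and $\omega_{\tau^q} = \omega_\tau^q$. Since $\ell \ne p$ and each $z^{\ell^j} - \pi$ is irreducible over the maximal
unramified extension of $K_v$, we can choose $\tau$ so that $\omega_\tau$ is injective on the $\ell$-primary part of $\QQ/\ZZ$.

Suppose $\tau^q$ fixes the cell $B(y_j,2r)$. Then $|\tau^q(y_j) - y_j| < |y_j|$, so
$\omega_\tau(q \ord(y_0)/e^j) = 1$. As $\ord(y_0)$ is a fixed nonzero rational number, it follows that
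$\ell^{\,j - j_0}$ divides $q$ for $j \ge j_0$, where $j_0$ is a constant.
Together with (\ref{WeightBound}), this verifies the hypothesis of Lemma \ref{GrowthLemma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ResThm}]
For $b \in \PP^1(\overline{k})$, let $U_b \subset \PP^1_\Berk$ be the open residue disc of $b$.
If $b \ne a$, then $\varphi(U_b) = U_{\tphi(b)}$. If in addition $b$ is not a critical point of $\tphi$,
then $\varphi$ is an isometry on $U_b$, and $\varphi^{\#} = 1$ there.

To study $U_a$, compose on the two sides with matrices in $\GL_2({\mathcal O}_v)$ so that $a = 0$ in the source
and $\tphi(a) = 0$ in the target. Write $F(z,1) = \sum f_i z^i$ and $G(z,1) = \sum g_i z^i$.
Then $\pi$ divides $f_0$, $f_1$ and $g_0$, while $g_1$ is a unit.
By Hensel's lemma, $G(z,1)$ has a root $\alpha$ divisible by $\pi$, and the cofactor is prime to $F$ modulo $\pi$.
So $\Res(F,G)$ is a unit times $F(\alpha,1)$, which is congruent to $f_0$ modulo $\pi^2$. Thus
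\begin{equation} \label{SimpleRes}
\ordRes(\varphi) = 1 \quad \text{if and only if} \quad \ord(f_0) = 1 \ .
\end{equation}
For $|\pi| < |z| < 1$ we have $|F(z,1)| < |z| = |G(z,1)|$. On the closed disc $\Delta = \{|z| \le |\pi|\}$,
the function $1/\varphi(\pi w)$ is a power series in $w$ whose reduction has degree $1$.
Returning to the original coordinates, we conclude that $\varphi(U_a \backslash \Delta) \subset U_{\tphi(a)}$,
that $\varphi^{\#} = |\pi|^{-1}$ on $\Delta$, and that $\varphi$ maps the boundary point of $\Delta$ to $\zeta_G$.

\smallskip
(A) Since $\deg(\tphi) \ge 2$, the point $\zeta_G$ is a repelling fixed point, and so lies in $J$.
Let $U$ be the union of the $U_b$ for which the forward orbit of $b$ (including $b$) avoids $a$.
This set is open and forward invariant, so it contains no iterated preimage of $\zeta_G$.
These preimages are dense in $J$, so $U \cap J$ is empty.
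Since $a$ is not periodic, $U_{\tphi(a)} \subset U$, and hence $J \cap U_a \subset \Delta$.

Thus $J$ lies in the union of $\{\zeta_G\}$, $\Delta$, and the discs $U_b$ with $b \ne a$ an iterated preimage of $a$.
By hypothesis none of these $b$ is critical; in particular $\tphi$ is separable.
So $\varphi^{\#} = 1$ on $J \backslash \Delta$, and $J$ contains no critical point.
The open set $U_a$ contains a preimage of $\zeta_G$, so $\mu(\Delta) = \mu(U_a) > 0$.
Therefore $L = \mu(\Delta) \log|\pi|^{-1} > 0$, and Theorem \ref{MainThm}(A) applies.

\smallskip
(B) Let $\tau \in G_v$ be a lift of Frobenius. By Proposition \ref{TightProp}, $U_a$ contains a ball of radius $r$
and mass $\eta > 0$. If $\tphi^{\,n}(b) = a$, then $\varphi^n$ maps $U_b$ isometrically onto $U_a$.
So $U_b$ contains a cell of weight at least $\eta d^{-n}$.
The length of the $\tau$-orbit of this cell is divisible by $[k(b):k]$. Now apply Lemma \ref{GrowthLemma}.

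\smallskip
(C) Put $e = d-1$, and let $p > d$. We count triples $(a,f,g)$, where $a \in \PP^1(\FF_p)$ and $f, g$ are coprime
binary forms of degree $e$ over $\FF_p$. Put $\tphi = f/g$. For each $a$, there are $(1/e + o(1))p^{2d}$ pairs $(f,g)$
for which the form defining $\tphi^{\,-1}(a)$ is irreducible, as $p \to \infty$.
For these, $a \notin \tphi(\PP^1(\FF_p))$, so $a$ is not periodic.

The forward orbit of a critical point contains at most one point of
$\PP^1(\FF_p) \backslash \tphi(\PP^1(\FF_p))$, namely its first $\FF_p$-rational point.
Hence the hypothesis on critical orbits excludes at most $(2e-2)p^{2d}$ of our triples.
Multiplying $f$ and $g$ by a fixed linear form vanishing at $a$, we obtain $(1/e + o(1))p^{2d+1}$ distinct pairs $(F,G)$
modulo $p$. By (\ref{SimpleRes}), a proportion $1 - 1/p$ of their lifts modulo $p^2$ have $\ordRes = 1$.

So for large $p$, part (A) applies to a proportion at least $1/(2ep)$ of the primitive coefficient vectors modulo $p^2$.
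These conditions are independent at distinct primes, and $\prod_p (1 - 1/(2ep)) = 0$.
This proves the first assertion.

For the second, fix a prime $p \equiv 1 \pmod{4e}$ and a prime $\ell$ dividing $e$.
Let $a$ generate $\FF_p^{\times}$, and take $\tphi(z) = z^e$.
The critical points $0$ and $\infty$ are fixed, and $a$ is not periodic since it is not an $e$-th power in $\FF_p$.
If $b^{e^j} = a$, the multiplicative order of $b$ is divisible by $\ell^{\,j + \ord_\ell(p-1)}$.
Since $\ord_\ell(p^t - 1) = \ord_\ell(p-1) + \ord_\ell(t)$, the degree of $b$ is divisible by $\ell^j$.
Thus (B) applies to every map in a nonempty set of residue classes modulo $p^2$.
\end{proof}

\section{Examples} \label{ExamplesSection}

\noindent{\bf Example 2.1}. The function $\varphi(z) = z^2 + \dfrac{3}{z+1}$\,, with $K = \QQ$.

\smallskip
Its resultant is $\pm 3$. At $p = 3$ the reduction is $z^2$ and the hole is $-1$, which is neither periodic
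nor in a critical orbit. The $n$-th preimages of $-1$ are the primitive $2^{n+1}$-th roots of unity.
For $n \ge 2$ they have degree $2^{n-1}$ over $\FF_3$. By Theorem \ref{ResThm}(B), there is an $A$ such that
$\Bd(A,D)$ holds for all $D \ge 3$.

\medskip
\noindent{\bf Example 2.2}. Polynomials with a non-repelling cycle.

\smallskip
Let $\varphi$ be a polynomial without potential good reduction at $v$, where $p > d$.
Suppose it has a finite periodic point $x$ which is not repelling at $v$, and that $J$ contains no critical point.
We check that Theorem \ref{MainThm}(B) applies.

We can assume $\varphi$ is monic. Let $\mathcal G$ be its escape rate. Then
\begin{equation*}
L \ = \ \int \log|\varphi'| \, d\mu \ = \ \sum_{\varphi'(c) = 0} {\mathcal G}(c) \ .
\end{equation*}
When $p > d$, a polynomial whose critical orbits are all bounded has potential good reduction (see \cite{An}).
So some critical point escapes, and $L > 0$.

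Let $q$ be the period of $x$, and write $\varphi^q(x+z) = x + \sum_{i \ge 1} a_i z^i$, where $|a_1| \le 1$.
Let $\Delta$ be the closed disc about $x$ of radius $\min_{i \ge 2} |a_i|^{-1/(i-1)}$.
Then $\varphi^q$ maps $\Delta$ onto itself with some degree $e \ge 2$.
This degree is a product of integers at most $d$, so it is prime to $p$.
The only point of $J$ in $\Delta$ is its boundary point, and $J$ is not a single point, so $J$ has points outside $\Delta$.
The iterates of any larger disc exhaust the affine line, so every larger disc meets $J$ outside $\Delta$.
Sending the complement of $\Delta$ to $\{|z| < 1\}$, we obtain a ramified annulus.

When $d = 3$, the hypothesis on critical points is automatic. One critical point escapes.
Some disc in the cycle of $\Delta$ is mapped with degree at least $2$, so it contains the other one, which is therefore not in $J$.

\medskip
\noindent{\bf Example 2.3}. Latt\`es maps.

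\smallskip
Let $E/K$ be an elliptic curve with multiplicative reduction at $v$, where $p$ is odd, and let $\varphi$ be
induced by doubling. Then $J$ is a segment in $\HH_\Berk$ on which $\varphi$ acts as a tent map
(\cite{FRL2}, \S5.1). It contains no critical point, and there is a ramified annulus at its fixed endpoint.
However, a torsion point of order $3^j$ gives a point of period $3^{j-1}$ and degree at most $9^j$.
So for each $A$, the statement $\Bd(A,D)$ fails for all large $D$. Here $L = 0$.

\medskip
\noindent{\bf Example 2.4}. The function $\varphi(z) = z^2 + c$, with $|c| > 1$ and $p$ odd.

\smallskip
This place is expanding, but $J \subset K_v(\sqrt{-c})$. An open subgroup of $G_v$ fixes every cell of
positive weight, so Proposition \ref{KeyProp} gives nothing for large $D$.

\section{Discussion and Questions} \label{QuestionsSection}

The results fall short of the dynamical Lehmer conjecture in three ways.

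\begin{enumerate}
\item {\em Can the bound be made polynomial in $1/D$?}
The main loss is in step (i) of Proposition \ref{KeyProp}. The energy estimate guarantees a visit to a ball of mass $\delta$
only after more than $\delta^{-2}$ iterates, whereas about $\delta^{-1}$ should suffice.
To do better, one would want to know that visits at different times are nearly independent.
This is a question about equidistribution on $\PP^1 \times \PP^1$.

\smallskip
\item {\em Does the hypothesis of Theorem \ref{ResThm}$(B)$ usually hold?}
This concerns only the factorization of iterates over a finite field. Suppose it holds for a proportion,
bounded below independently of $p$, of the triples counted in the proof of Theorem \ref{ResThm}(C).
Then that proof gives $\Bd(A,D)$ for all $D$, for a set of maps of density one. We have not been able to show this.

\smallskip
\item {\em What happens when there is no suitable place?}
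The argument needs a bad place at which the local Galois group acts on the Julia set through an infinite quotient.
It says nothing about maps with everywhere potential good reduction, or about quadratic polynomials.
\end{enumerate}

\end{document}
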